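# The Approximation Threshold of the Normalized Cut Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The normalized cut norm of a matrix is the largest absolute sum of a submatrix divided by the square root of its area. It measures the jumbledness of a graph and, up to a constant factor, the variance that a two-way clustering can explain. The spectral norm approximates it within $O(\log n)$ for $n\times n$ matrices, and within $O(\log\Delta)$ for symmetric matrices with at most $\Delta$ nonzero entries per row. This paper shows that both guarantees are optimal in order, even for positive semidefinite matrices. Approximation within $c\log\Delta$ is NP-hard for an absolute constant $c>0$. Under the gap exponential time hypothesis (Gap-ETH), no polynomial-time algorithm has ratio $o(\log n)$. The proof combines an eigenvalue form of parallel repetition with an explicit multiscale embedding. The logarithmic threshold in $n$ carries over to the jumbledness of regular graphs and to the explained variance in $k$-means.

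**Index Terms.** Normalized cut norm, ratio optimization, hardness of approximation, expander mixing lemma, $k$-means.

## I. Introduction

Many discrete problems ask for the maximum of a Rayleigh quotient over indicator vectors. For a real $n\times n$ matrix $\mathbf A$, the general form of this quantity is the *normalized cut norm*

$$
\nu(\mathbf A)=\max_{\emptyset\ne S,T\subseteq[n]}\frac{|\mathbf 1_S^\top\mathbf A\mathbf 1_T|}{\sqrt{|S||T|}},\tag{1}
$$

also called the discrete Rayleigh norm. For the centered adjacency matrix of a regular graph, it is the best constant in the expander mixing lemma. For the Gram matrix of centered data, it is within a factor two of the largest drop in squared error obtainable by splitting the data into two clusters.

### A. Motivation

Two close relatives of (1) are tractable. Without the denominator we have the cut norm, which Alon and Naor [1] approximate within a constant factor. With the denominator but with nonnegative entries, the linear program of Charikar [2] finds the exact optimum. Centering creates negative entries, however, and then the best known ratio is the logarithmic one given by the spectral norm. Three questions arise:

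- *Does the normalized cut norm have a constant-factor approximation?*
- *Can any efficient algorithm improve on the order of the spectral guarantee?*
- *Is the problem easier for positive semidefinite matrices, or for unweighted graphs?*

We answer the first question negatively assuming $\mathrm P\ne\mathrm{NP}$. We answer the second negatively under the same assumption in terms of sparsity, and under Gap-ETH in terms of dimension. The bounds in terms of dimension hold for both classes in the third question.

### B. Literature Review

Kannan and Vinay [3] introduced (1) as a density measure for directed graphs and approximated it by a singular value. For signed matrices, Bollobás and Nikiforov [4] and Bilu and Linial [5] showed that the spectral norm exceeds $\nu$ by at most a logarithmic factor, which gives a converse to the expander mixing lemma. Deshpande, Kannan, and Srivastava [6] developed rounding algorithms with logarithmic loss, and Lev [7] refined the inequality. Examples in [4], [5], [7] show that the logarithm is necessary for the spectral norm, but they do not constrain other algorithms.

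Bhaskara *et al.* [8] studied quadratic ratios over $\{0,\pm1\}^n$. They gave a polylogarithmic approximation in the positive semidefinite case. For matrices with zero diagonal, they excluded an approximation scheme under $\mathrm P\ne\mathrm{NP}$ and constant factors under an average-case hypothesis. Tang, Han, and Zhang [9] obtained planted-clique lower bounds for a variant of (1) with a sparsity restriction. We know of no earlier superconstant NP-hardness for (1).

Our reduction follows an outline of Guruswami *et al.* [10] and Briët, Regev, and Saket [11]: encode label consistency by linear algebra, and then apply an embedding that separates basis vectors from spread vectors. Here we need a soundness bound that is polynomially small in the alphabet size and that holds however unevenly the Euclidean norm is distributed among the vertices. We derive it from Raz's theorem [12]. The operator view of repetition appears in Dinur and Steurer [13], and the use of uninformative rounds in Feige and Kilian [14]. Saving size by unordered repetition is an idea from Dinur [15] and Manurangsi and Raghavendra [16]. Our embedding reproduces the multiscale profile of the examples in [4], [5], [7].

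### C. Main Results

The first result is that $\Theta(\log\Delta)$ is the approximation threshold of (1) on symmetric matrices with at most $\Delta$ nonzero entries per row, unless $\mathrm P=\mathrm{NP}$.

The second concerns the dimension. Gap-ETH excludes every ratio $o(\log n)$. Weaker assumptions exclude $c\log n/\log\log\log n$ and $(\log n)^{1-\epsilon}$.

The third transfers the bounds in $n$ to two applications. The second singular value is an order-optimal efficient estimate of jumbledness. Splitting along the first principal component is order-optimal for maximizing the variance explained by a fixed number of clusters.

### D. Paper Organization and Notation

Section II states the thresholds. Section III encodes a formula as a block matrix, and Section IV turns that matrix into an instance of (1). Section V treats the applications, and Section VI concludes.

Bold letters denote vectors and matrices. We write $[n]=\{1,\dots,n\}$, $\mathbf I$ for the identity, $\mathbf 1$ for the all-ones vector, and $\mathbf 1_S$ for the indicator vector of $S$. The symbol $\|\cdot\|$ means the Euclidean norm of a vector or the spectral norm of a matrix. Absolute values, powers, and inequalities of vectors are entrywise. The symbol $\log$ means the base-two logarithm.

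## II. Problem Statement

An algorithm has *ratio* $\alpha$ if it always returns a number in $[\mathrm{OPT}/\alpha,\mathrm{OPT}]$. A lower bound for this task also applies to algorithms that return a feasible solution. All algorithms and reductions are deterministic, and all inputs are rational.

For $\mathbf A\succeq0$, the Cauchy–Schwarz inequality shows that (1) is attained with $S=T$. Splitting a ternary vector into its positive and negative parts then gives

$$
\nu(\mathbf A)\le\max_{\mathbf 0\ne\mathbf z\in\{0,\pm1\}^n}\frac{\mathbf z^\top\mathbf A\mathbf z}{\|\mathbf z\|^2}\le2\nu(\mathbf A).\tag{2}
$$

Our results therefore also cover the positive semidefinite problem of [8].

The known upper bound is as follows. For a nonzero symmetric $\mathbf A$, let $h$ be its largest absolute row sum divided by $\|\mathbf A\|$. Theorem 2 of [7] states that

$$
\frac{\|\mathbf A\|}{32\sqrt2\,(\ln h+4)}\le\nu(\mathbf A)\le\|\mathbf A\|.\tag{3}
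$$

If each row has at most $\Delta$ nonzero entries, then $h\le\sqrt\Delta$. Hence the ratios $O(\log\Delta)$ and $O(\log n)$ are achievable in polynomial time.

We use two standard hypotheses about 3-CNF formulas with $m$ clauses. The exponential time hypothesis (ETH) says that, for some $\eta>0$, satisfiability cannot be decided in time $O(2^{\eta m})$ [17]. Gap-ETH says the same about distinguishing satisfiable formulas from those in which every assignment violates some fixed positive fraction of the clauses [15], [16].

**Proposition 1 (Threshold in Sparsity).** *There are constants $c>0$ and $\Delta_0$ such that, for every fixed $\Delta\ge\Delta_0$, it is NP-hard to approximate $\nu$ within $c\log\Delta$ on positive semidefinite matrices with at most $\Delta$ nonzero entries per row.*

**Proposition 2 (Threshold in Dimension).** *On positive semidefinite matrices of order $n$, no polynomial-time algorithm approximates $\nu$ within*

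1. *any constant, unless $\mathrm P=\mathrm{NP}$;*
2. *$(\log n)^{1-\epsilon}$ for any fixed $\epsilon\in(0,1)$, unless NP has quasi-polynomial-time algorithms;*
3. *$c\log n/\log\log\log n$ for some constant $c>0$, unless ETH fails;*
4. *any ratio $o(\log n)$, unless Gap-ETH fails.*

Both statements are deduced in Appendix B from the reduction built in the next two sections.

## III. From Formulas to Block Matrices

### A. Preliminary

Throughout, a formula has $m$ clauses, each clause contains three distinct variables, and each variable occurs in exactly five clauses. It is a YES instance if it is satisfiable. It is a NO instance if every assignment violates at least $\delta m$ clauses. For a sufficiently small constant $\delta>0$, the following facts are known.

**(F1)** Distinguishing YES from NO is NP-hard [18]. The reductions of [18], [19] from gap 3-SAT to this form have linear size, so Gap-ETH excludes time $O(2^{\eta m})$ for some $\eta>0$. By the quasi-linear PCP theorem [20], ETH excludes time $2^{O(m/\log^\kappa m)}$ for some constant $\kappa$.

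**(F2)** In the clause–variable game, one prover receives a uniform clause and returns an assignment satisfying it. The other receives a uniform variable of that clause and returns a bit. They win if they agree on the variable. On a NO instance the value is at most $1-\delta/3$. By [12], the $s$-fold parallel repetition then has value at most $\rho^s$, where $\rho\in(0,1)$ depends only on $\delta$.

**(F3)** There are constants $d_0$ and $\lambda_0<1$ with the following property. For every $N$, one can build in polynomial time a $d_0$-regular multigraph on $N$ vertices whose nontrivial normalized eigenvalues lie in $[-\lambda_0,\lambda_0]$; see, e.g., [20].

A *block matrix* with vertex set $V$ and $\Lambda$ labels is a rational symmetric matrix $\mathbf H$, indexed by $V\times[\Lambda]$, such that $0\preceq\mathbf H\preceq\mathbf I$. A vector $\mathbf h$ on this index set has blocks $\mathbf h_v\in\mathbb R^\Lambda$. It is *single-label* if each block has at most one nonzero entry, and it is a *labeling* if each block is a standard basis vector. We call $\mathbf H$

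- *complete* if $\mathbf h^\top\mathbf H\mathbf h\ge|V|/4$ for some labeling $\mathbf h$;
- *$\varepsilon$-sound* if $\mathbf h^\top\mathbf H\mathbf h\le\varepsilon\|\mathbf h\|^2$ for every single-label $\mathbf h$.

### B. Base Matrix

Take the clauses as vertices. The seven labels of a clause $c$ are its satisfying assignments, and $a(x)$ is the value that label $a$ gives to variable $x$. Let $c\cap c'$ be the set of variables shared by two clauses. With $\beta=1/14$, define three matrices by their entries at $((c,a),(c',a'))$:

$$
\begin{aligned}
\mathbf F&:\quad 1/m,\\
\mathbf P&:\quad \tfrac1{15}\,\#\{x\in c\cap c':a(x)=a'(x)\},\\
\mathbf Q&:\quad \mathbb 1[c=c']\Big(\mathbb 1[a=a']-\beta-\tfrac\beta3\,\#\{x\in c:a(x)=a'(x)\}\Big).
\end{aligned}
$$

The base matrix is

$$
\mathbf G=\beta\mathbf F+\beta\mathbf P+\mathbf Q.\tag{4}
$$

The term $\mathbf P$ rewards consistent labels, and $\mathbf F$ rewards spreading the weight over all clauses. The term $\mathbf Q$ makes every satisfying assignment a top eigenvector.

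**Lemma 1.** *The matrices $\mathbf F,\mathbf P,\mathbf Q$ are positive semidefinite, and $\mathbf G\preceq\mathbf I$. The labeling $\mathbf h$ induced by a satisfying assignment has $\mathbf h^\top\mathbf G\mathbf h=m$.*

*Proof:* For any $\mathbf h$, put $s_c=\sum_a h(c,a)$. For $x\in c$ and $b\in\{0,1\}$, put $s_{cxb}=\sum_{a:a(x)=b}h(c,a)$. Expanding the quadratic forms and applying Cauchy–Schwarz gives

$$
\begin{aligned}
\mathbf h^\top\mathbf F\mathbf h&=\frac1m\Big(\sum_cs_c\Big)^2\le\sum_cs_c^2,\\
\mathbf h^\top\mathbf P\mathbf h&=\frac1{15}\sum_{x,b}\Big(\sum_{c\ni x}s_{cxb}\Big)^2\le\frac13\sum_{c,\,x\in c,\,b}s_{cxb}^2,\\
\mathbf h^\top\mathbf Q\mathbf h&=\|\mathbf h\|^2-\beta\sum_cs_c^2-\frac\beta3\sum_{c,\,x\in c,\,b}s_{cxb}^2.
\end{aligned}
$$

Thus $\mathbf F,\mathbf P\succeq0$ and $\mathbf G\preceq\mathbf I$. Both $s_c^2$ and $\sum_bs_{cxb}^2$ are at most $7\|\mathbf h_c\|^2$, so $\mathbf Q\succeq(1-14\beta)\mathbf I=0$. For a satisfying assignment, $s_c=1$ and $s_{cxb}$ does not depend on $c$. Both displayed inequalities are then equalities. ∎

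### C. Parallel Repetition for Eigenvalues

The tensor power $\mathbf G^{\otimes t}$ is a block matrix with vertex set $[m]^t$ and $7^t$ labels. On a YES instance, the labeling induced by a satisfying assignment has quadratic form $m^t$. For NO instances, set

$$
\theta=1-\beta^3(1-\rho)\in(1/2,1).
$$

**Proposition 3.** *On a NO instance, $\mathbf G^{\otimes t}$ is $10\theta^{t/4}$-sound for every $t\ge1$.*

*Proof:* See Appendix A. ∎

**Remark 1.** Fact (F2) concerns uniformly weighted questions, whereas a single-label vector may be concentrated on very few vertices. The proof splits the vector into two parts. One is dominated by vectors that are constant in many coordinates, and (F2) applies to those coordinates. The other is made small by the averaging in $\mathbf F$.

### D. Reducing the Size and the Density

The matrix $\mathbf G^{\otimes t}$ is too large for Proposition 2 and too dense for Proposition 1. We fix these two problems separately.

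**Lemma 2.** *Let $1\le t\le m$. There are two constructions of a block matrix $\mathbf H$ with $7^t$ labels that is complete on YES instances and $11\theta^{t/4}$-sound on NO instances:*

- *(a) one that runs in time $(2m/t)^{O(t)}$;*
- *(b) one that runs in time $m^{O(t)}$ and gives $2^{O(t)}$ nonzero blocks in each block row.*

*Proof of (a):* There are $N=\binom{m+t-1}{t}\le(2em/t)^t$ sorted tuples $o\in[m]^t$. Let $[o]$ be the set of distinct rearrangements of $o$. For $v\in[o]$ and a label $b\in[7]^t$ of $o$, define the label $b^v$ of $v$ as follows: the $k$th occurrence of a clause in $v$ receives the entry that $b$ gives to its $k$th occurrence in $o$. The map $b\mapsto b^v$ is a bijection.

Put $r_o=\lceil N|[o]|/m^t\rceil$ and $V=\{(o,j):j\in[r_o]\}$, so that $|V|\le2N$. Define

$$
(\mathbf W\mathbf h)(v,b^v)=\frac1{r_o}\sum_{j=1}^{r_o}h((o,j),b)\quad\text{for }v\in[o],\qquad
\mathbf H=\frac N{m^t}\mathbf W^\top\mathbf G^{\otimes t}\mathbf W.
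$$

Choose $j_o$ uniformly from $[r_o]$ for each $o$, and let $\tilde h(v,b^v)=h((o,j_o),b)$. Then $\mathbf W\mathbf h=\mathbb E\,\tilde{\mathbf h}$ and

$$
\mathbb E\|\tilde{\mathbf h}\|^2=\sum_o\frac{|[o]|}{r_o}\sum_j\|\mathbf h_{(o,j)}\|^2\le\frac{m^t}N\|\mathbf h\|^2.
$$

By convexity, $\mathbf h^\top\mathbf H\mathbf h\le(N/m^t)\,\mathbb E[\tilde{\mathbf h}^\top\mathbf G^{\otimes t}\tilde{\mathbf h}]$. This proves $\mathbf H\preceq\mathbf I$. If $\mathbf h$ is single-label, then so is $\tilde{\mathbf h}$, and soundness follows from Proposition 3.

If $\mathbf h$ is the labeling of $V$ induced by a satisfying assignment, then $\mathbf W\mathbf h$ is the labeling of $[m]^t$ induced by it. Hence $\mathbf h^\top\mathbf H\mathbf h=N\ge|V|/2$.

It remains to compute $\mathbf H$ without listing $[m]^t$. Its entries are

$$
\frac N{m^tr_or_{o'}}\sum_{v\in[o],\,v'\in[o']}\ \prod_{i=1}^tG\big((v_i,b_i^v),(v_i',(b')_i^{v'})\big).
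$$

For fixed $o,o',b,b'$, the $i$th factor depends only on $v_i$, $v_i'$, and the two multisets of earlier entries. A dynamic program over pairs of submultisets of $o$ and $o'$ therefore evaluates the sum with at most $4^t$ states. Since $(2m/t)^t\ge\max\{m,2^t\}$, the total time is as claimed. ∎

*Proof of (b):* Let $\mathbf U$ be the $m\times m$ matrix with all entries $1/m$. Then $\beta\mathbf F=\mathbf U\otimes\beta\mathbf 1\mathbf 1^\top$, where the second factor is $7\times7$ and has norm $1/2$. The matrix $\mathbf L=\beta\mathbf P+\mathbf Q$ satisfies $0\preceq\mathbf L\preceq\mathbf I$ and has at most 13 nonzero blocks per block row. With each factor acting on the indicated coordinates,

$$
\mathbf G^{\otimes t}=\sum_{\mathcal I\subseteq[t]}\mathbf U^{\otimes\mathcal I}\otimes(\beta\mathbf 1\mathbf 1^\top)^{\otimes\mathcal I}\otimes\mathbf L^{\otimes([t]\setminus\mathcal I)}.
$$

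For each nonempty $\mathcal I$, replace $\mathbf U^{\otimes\mathcal I}$ by an even power of the normalized adjacency matrix from (F3) on $m^{|\mathcal I|}$ vertices. An exponent $O(t)$ makes the error at most $4^{-t}$ in norm. This power is positive semidefinite and has $2^{O(t)}$ nonzero entries per row.

The new sum $\tilde{\mathbf H}$ is therefore positive semidefinite, has the required sparsity, and satisfies $\|\tilde{\mathbf H}-\mathbf G^{\otimes t}\|\le2^{-t}$. Because $2^{-t}\le\min\{1/2,\theta^{t/4}\}$, the matrix $\mathbf H=\tilde{\mathbf H}/2$ has all the stated properties. ∎

## IV. Hardness Analysis

### A. Multiscale Embedding

The next lemma gives a scaled isometry that sends each basis vector to a ternary vector. A vector with no large entry is instead spread over $J$ scales of magnitude, and so correlates poorly with every indicator vector.

**Lemma 3.** *For integers $\Lambda,J\ge1$, one can construct in time polynomial in $\Lambda2^J$ an integer $D\ge1$ and a matrix $\boldsymbol\Gamma$ with $\Lambda$ columns and entries in $\{0,\pm1\}$, such that $\boldsymbol\Gamma^\top\boldsymbol\Gamma=D\mathbf I$, $\boldsymbol\Gamma^\top\mathbf 1=\mathbf 0$, and*

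$$
|\mathbf 1_S^\top\boldsymbol\Gamma\mathbf y|\le13\sqrt{\frac{D|S|}J}\,\Big(\|\mathbf y\|^2+2^J\|\mathbf y\|_\infty^2\Big)^{1/2}\tag{5}
$$

*for every set $S$ of rows and every $\mathbf y\in\mathbb R^\Lambda$.*

*Proof:* Let $q$ be the least power of two with $q\ge\max\{\Lambda,2^{J+1}\}$. Identify the columns with distinct elements $a\in\mathbb F_q$. For each $j\in[J]$, fix a function $\psi_j:\mathbb F_q\to\{0,\pm1\}$ that takes each of the values $+1$ and $-1$ exactly $2^{-j-1}q$ times.

For each $j$ and each polynomial $p$ of degree at most three over $\mathbb F_q$, include $2^j$ copies of the row $(\psi_j(p(a)))_a$. Level $j$ thus has $2^jq^4$ rows. For uniform $p$, the variables $\psi_j(p(a))$ are four-wise independent and symmetric, with second and fourth moments $2^{-j}$. The two identities follow, with $D=Jq^4$.

To prove (5), normalize so that $\|\mathbf y\|^2+2^J\|\mathbf y\|_\infty^2=1$. The variable $Y_j=\sum_ay_a\psi_j(p(a))$ satisfies

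$$
\mathbb EY_j^2\le2^{-j},\qquad
\mathbb EY_j^4\le3\cdot4^{-j}\|\mathbf y\|^4+2^{-j}\|\mathbf y\|_\infty^2\|\mathbf y\|^2\le4\cdot4^{-j}.
$$

Write $|S|=sq^4$ with $s>0$. The absolute contribution of level $j$ to $\mathbf 1_S^\top\boldsymbol\Gamma\mathbf y$ is at most

$$
2^jq^4\,\mathbb E|Y_j|\le q^42^{j/2}.
$$

By Hölder's inequality, it is also at most

$$
|S|^{3/4}\big(2^jq^4\,\mathbb EY_j^4\big)^{1/4}\le\sqrt2\,q^4s^{3/4}2^{-j/4}.
$$

Use the first bound when $2^j\le s$ and the second when $2^j>s$. The two geometric series sum to at most

$$
q^4\sqrt s\left(\frac1{1-2^{-1/2}}+\frac{\sqrt2}{1-2^{-1/4}}\right)\le13q^4\sqrt s=13\sqrt{D|S|/J}.\qquad∎
$$

### B. Gap Reduction

**Proposition 4.** *There are constants $C$ and $t_0$ such that, for $t_0\le t\le m$, a formula can be transformed into a rational symmetric matrix $\mathbf A$ of order $n\ge t$ with $0\preceq\mathbf A\preceq\mathbf I$, $\mathbf A\mathbf 1=\mathbf 0$, and*

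$$
\nu(\mathbf A)\ge1/8\ \text{ on YES instances},\qquad\nu(\mathbf A)\le C/t\ \text{ on NO instances}.\tag{6}
$$

*The transformation can be carried out either (a) in time $(2m/t)^{Ct}$, or (b) in time $m^{Ct}$ with at most $2^{Ct}$ nonzero entries in each row of $\mathbf A$.*

*Proof:* Let $J=\lfloor\log(\theta^{-t/4}/11)\rfloor$. If $t_0$ is large enough, then $1\le J\le t$ and $J=\Omega(t)$. Take $\mathbf H$ from the corresponding part of Lemma 2. It is $2^{-J}$-sound on NO instances. Take $\boldsymbol\Gamma$ from Lemma 3 with $\Lambda=7^t$, and set

$$
\mathbf A=\frac1D(\mathbf I\otimes\boldsymbol\Gamma)\,\mathbf H\,(\mathbf I\otimes\boldsymbol\Gamma)^\top.
$$

The number of rows of $\boldsymbol\Gamma$ is between $7^t$ and $2^{O(t)}$. Together with the identities in Lemma 3, this gives every claim except (6).

On a YES instance, let $\mathbf h$ be a labeling with $\mathbf h^\top\mathbf H\mathbf h\ge|V|/4$. The vector $\mathbf z=(\mathbf I\otimes\boldsymbol\Gamma)\mathbf h$ is ternary. It satisfies $\|\mathbf z\|^2=D|V|$ and $\mathbf z^\top\mathbf A\mathbf z=D\,\mathbf h^\top\mathbf H\mathbf h$. By (2), $\nu(\mathbf A)\ge1/8$.

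On a NO instance, fix a nonempty set $S$, and let $S_v$ be its part in block $v$. There is a unit vector $\mathbf u$ such that, with $\mathbf y=\mathbf H^{1/2}\mathbf u$,

$$
\sqrt{\mathbf 1_S^\top\mathbf A\mathbf 1_S}=\frac1{\sqrt D}\sum_v\mathbf 1_{S_v}^\top\boldsymbol\Gamma\mathbf y_v.\tag{7}
$$

We have $\|\mathbf y\|\le1$. Let $\boldsymbol\Pi$ be the coordinate projection that keeps one entry of largest magnitude in each block of $\mathbf y$. Its range consists of single-label vectors, so soundness gives

$$
\sum_v\|\mathbf y_v\|_\infty^2=\|\boldsymbol\Pi\mathbf H^{1/2}\mathbf u\|^2\le\|\boldsymbol\Pi\mathbf H\boldsymbol\Pi\|\le2^{-J}.
$$

Apply (5) to each term of (7), and then apply Cauchy–Schwarz over $v$. This yields

$$
\mathbf 1_S^\top\mathbf A\mathbf 1_S\le\frac{169}J\,|S|\sum_v\Big(\|\mathbf y_v\|^2+2^J\|\mathbf y_v\|_\infty^2\Big)\le\frac{338}J\,|S|.
$$

Since $\mathbf A\succeq0$, we conclude that $\nu(\mathbf A)\le338/J\le C/t$. ∎

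## V. Two Application Cases

The proof of Proposition 2 uses only a gap of $\Omega(t)$ and a running time of $(2m/t)^{O(t)}$. It therefore applies to any problem obtained from Proposition 4(a) by a polynomial-time transformation that preserves the gap up to a constant factor.

### A. Jumbledness of Regular Graphs

Consider a $d$-regular graph on $N$ vertices with adjacency matrix $\mathbf B$, and write $e(S,T)=\mathbf 1_S^\top\mathbf B\mathbf 1_T$. Its *jumbledness*, in the two-set form of Thomason's notion [21], is the least $\alpha$ such that

$$
\Big|e(S,T)-\frac dN|S||T|\Big|\le\alpha\sqrt{|S||T|}\quad\text{for all }S,T.
$$

Thus $\alpha=\nu(\mathbf B-\frac dN\mathbf 1\mathbf 1^\top)$. By (3), the second singular value of $\mathbf B$ estimates $\alpha$ within $O(\log N)$.

**Proposition 5.** *All four parts of Proposition 2 hold for the jumbledness of simple $N/2$-regular graphs, with $N$ in place of $n$.*

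*Proof:* Take $\mathbf A$ from Proposition 4(a). Let $r$ be the least power of two with $r\ge5nt$, and put $s=r^3$. Since $|A_{ij}|\le1$, we can choose functions $\chi_{ij}=\chi_{ji}:\mathbb F_r\to\{\pm1\}$ whose means are within $2/r$ of $A_{ij}$. Define a symmetric sign matrix $\mathbf M$ on $[n]\times\mathbb F_r^3$ by

$$
M((i,x),(j,y))=\chi_{ij}(x_1y_1+x_2y_2+x_3y_3).
$$

Expand $\chi_{ij}$ in additive characters. By Parseval's identity, the absolute values of the coefficients sum to at most $\sqrt r$. Each nontrivial character gives an $s\times s$ Hadamard matrix, which has norm $\sqrt s$. Block $(i,j)$ of $\mathbf M$ therefore differs from $A_{ij}\mathbf 1\mathbf 1^\top$ by at most $2s/r+\sqrt{rs}=3s/r$ in norm.

Reset the diagonal of $\mathbf M$ to $-1$, a change of norm at most 2. Then

$$
\|\mathbf M-\mathbf A\otimes\mathbf 1\mathbf 1^\top\|\le3ns/r+2\le s/t.
$$

The matrix

$$
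\mathbf B=\frac12\mathbf 1\mathbf 1^\top+\frac12\begin{pmatrix}\mathbf M&-\mathbf M\\-\mathbf M&\mathbf M\end{pmatrix}
$$

is the adjacency matrix of a simple $N/2$-regular graph with $N=2ns=n^{O(1)}$. After reordering indices, $\mathbf B-\frac12\mathbf 1\mathbf 1^\top$ is within $s/t$ in norm of $\frac12\mathbf w\mathbf w^\top\otimes\mathbf A$, where $\mathbf w\in\{\pm1\}^{2s}$ has $s$ entries of each sign.

Copying an optimal set for $\mathbf A$ into the $s$ positive positions shows that $\nu(\mathbf w\mathbf w^\top\otimes\mathbf A)\ge s\nu(\mathbf A)$. Conversely, a set $S$ with slices $S_1,\dots,S_{2s}$ satisfies

$$
\Big\|\mathbf A^{1/2}\sum_kw_k\mathbf 1_{S_k}\Big\|\le\sum_k\sqrt{\nu(\mathbf A)|S_k|}\le\sqrt{2s\,\nu(\mathbf A)|S|},
$$

so $\nu(\mathbf w\mathbf w^\top\otimes\mathbf A)\le2s\nu(\mathbf A)$. Because $\nu$ is a norm bounded by the spectral norm,

$$
\frac{\nu(\mathbf A)}2-\frac1t\le\frac\alpha s\le\nu(\mathbf A)+\frac1t.
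$$

By (6), the gap is $\Omega(t)$ for large $t$. ∎

**Remark 2.** The cut decomposition of Bodwin and Vempala [22] maximizes (1) on a residual matrix in each round. The arXiv version invokes [2] for this step, although residuals can have negative entries. On a regular graph, the first round may select the whole vertex set, after which the residual is $\mathbf B-\frac dN\mathbf 1\mathbf 1^\top$. By Proposition 5, the next selection is NP-hard even up to a constant factor. This does not affect the existence of the decomposition.

### B. Explained Variance in $k$-Means

Let $\mathbf x_1,\dots,\mathbf x_n$ have mean zero. For a partition into at most $k$ nonempty clusters $S_j$, the $k$-means cost is $\sum_i\|\mathbf x_i\|^2$ minus the *explained variance*

$$
\sum_j\frac{\big\|\sum_{i\in S_j}\mathbf x_i\big\|^2}{|S_j|}.\tag{8}
$$

Maximizing (8) and minimizing the cost have the same optimal partitions, but an approximation ratio for the cost gives none for (8).

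**Proposition 6.** *Fix $k\ge2$. The best threshold split along the first principal component approximates the maximum of (8) within $2k(1+\ln n)$. When the dimension is part of the input, all four parts of Proposition 2 hold for this problem.*

*Proof:* Let $\mathbf X$ be the Gram matrix of the points. Each term of (8) is at most $\nu(\mathbf X)$, and any nonempty set can serve as a cluster. Hence

$$
\nu(\mathbf X)\le\mathrm{OPT}\le k\nu(\mathbf X)\le k\|\mathbf X\|.\tag{9}
$$

The guarantee follows from the standard thresholding argument. Let $y_i$ be the projections on the first principal direction, so that $\sum_iy_i^2=\|\mathbf X\|$. Let $\mu$ be the best value of (8) over all splits of the sorted list. The $j$th largest positive projection is at most $\sqrt{\mu/j}$, and the same bound holds for the magnitudes of the negative ones. Thus $\|\mathbf X\|\le2\mu(1+\ln n)$.

For hardness, take as points the rows of $\mathbf A$ from Proposition 4(a). They have mean zero and Gram matrix $\mathbf A^2$. Cauchy–Schwarz and $\mathbf A^2\preceq\mathbf A$ give $\nu(\mathbf A)^2\le\nu(\mathbf A^2)\le\nu(\mathbf A)$. By (9), the optimum is at least $1/64$ on YES instances and at most $kC/t$ on NO instances. ∎

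## VI. Conclusion

The logarithmic loss of the spectral method for the normalized cut norm is unavoidable for polynomial-time algorithms. In terms of sparsity this follows from $\mathrm P\ne\mathrm{NP}$. In terms of dimension it follows from Gap-ETH, and it extends to jumbledness and explained variance.

Two refinements remain open. Our bound excludes every ratio $o(\log n)$, but it does not give a single constant $c$ for which $c\log n$ is hard. Also, our sparse instances are signed and our unweighted graphs are dense, so the threshold for jumbledness on bounded-degree graphs is not determined here.

## Appendix A: Proof of Proposition 3

Fix a label $a(v)\in[7]^t$ for each $v\in[m]^t$. Let $\mathbf M$ be the corresponding principal submatrix of $\mathbf G^{\otimes t}$:

$$
M(v,v')=\prod_{i=1}^tG\big((v_i,a_i(v)),(v_i',a_i(v'))\big).
$$

It is positive semidefinite. We must show that $\mathbf f^\top\mathbf M\mathbf f\le10\theta^{t/4}$ for every unit vector $\mathbf f$ on $[m]^t$.

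*Step 1: Two preliminary bounds.* Let $U(c,c')=1/m$ and $K(c,c')=|c\cap c'|/15$. Both matrices are symmetric and stochastic, and $P((c,a),(c',a'))\le K(c,c')$. The matrix $\mathbf Q$ is block diagonal and positive semidefinite, with diagonal entries $1-2\beta$. Its entries are therefore at most $1-2\beta$ in magnitude, and

$$
\big|G((c,a),(c',a'))\big|\le\beta U(c,c')+\beta P((c,a),(c',a'))+(1-2\beta)I(c,c').\tag{10}
$$

The right side is at most the $(c,c')$ entry of $\beta\mathbf U+(1-\beta)\tilde{\mathbf K}$, where $\tilde{\mathbf K}=(\beta\mathbf K+(1-2\beta)\mathbf I)/(1-\beta)$ is symmetric and stochastic. Every symmetric stochastic matrix has norm one.

Next, for any two maps $b,b':[m]^s\to[7]^s$,

$$
\sum_{u,u'\in[m]^s}\ \prod_{i=1}^sP\big((u_i,b_i(u)),(u_i',b_i'(u'))\big)\le m^s\rho^s.\tag{11}
$$

To see this, draw independently for each $i$ a uniform variable $x_i$ and two independent uniform clauses $u_i,u_i'$ containing it. There are $3m/5$ variables, so each triple has probability $1/(15m)$. The left side of (11), divided by $m^s$, is thus the probability that $b(u)$ and $b'(u')$ agree on $x_i$ in every coordinate $i$. This is the winning probability in the repeated game when the clause prover uses $b$, while the variable prover samples $u'$ privately and uses $b'$. Now apply (F2).

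*Step 2: Splitting the vector.* Let $\mathcal I\subseteq[t]$ contain each coordinate independently with probability $\beta$. Let $\mathbf U_{\mathcal I}$ be the orthogonal projection that averages over the coordinates in $\mathcal I$, and define

$$
\mathbf r_{\mathcal I}=(\mathbf U_{\mathcal I}\mathbf f^2)^{1/2}.
$$

Then $\|\mathbf r_{\mathcal I}\|=1$, and $r_{\mathcal I}(v)$ does not depend on the coordinates of $v$ in $\mathcal I$.

Put $\tau=\theta^{-t/8}$. Call $v$ *light for $\mathcal I$* if $|f(v)|\le\tau r_{\mathcal I}(v)$. Write $\mathbf f=\mathbf f_1+\mathbf f_2$, where $\mathbf f_1$ is the restriction of $\mathbf f$ to those $v$ with

$$
\Pr_{\mathcal I}[v\text{ is light for }\mathcal I]\ge\tau^{-2}.
$$

*Step 3: The part $\mathbf f_1$.* On its support, $\tau^{-2}|f(v)|\le\tau\,\mathbb E_{\mathcal I}r_{\mathcal I}(v)$. With $\mathcal I'$ an independent copy of $\mathcal I$, it follows that

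$$
\mathbf f_1^\top\mathbf M\mathbf f_1\le\tau^6\,\mathbb E_{\mathcal I,\mathcal I'}\sum_{v,v'}r_{\mathcal I}(v)\,|M(v,v')|\,r_{\mathcal I'}(v').\tag{12}
$$

Bound each factor of $|M(v,v')|$ by (10). The resulting product is an expectation in which each coordinate independently selects $\mathbf U$, $\mathbf P$, or $\mathbf I$, with probabilities $\beta$, $\beta$, and $1-2\beta$. Let $\mathcal Z$ be the set of coordinates in $\mathcal I\cap\mathcal I'$ that select $\mathbf P$. Each coordinate lies in $\mathcal Z$ independently with probability $\beta^3$.

Condition on $\mathcal I$, $\mathcal I'$, and the selections. Outside $\mathcal Z$, replace every factor $P$ by its upper bound $K$. The factors outside $\mathcal Z$ then form a symmetric stochastic matrix $\mathbf K'$ that does not involve labels.

Let $w,w'$ be the restrictions of $v,v'$ to $[t]\setminus\mathcal Z$. The values $r_{\mathcal I}(v)$ and $r_{\mathcal I'}(v')$ depend only on $w$ and $w'$, respectively. For fixed $w$ and $w'$, inequality (11) applies to the sum over the coordinates in $\mathcal Z$. The conditional sum is therefore at most

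$$
\rho^{|\mathcal Z|}m^{|\mathcal Z|}\sum_{w,w'}r_{\mathcal I}(w)K'(w,w')r_{\mathcal I'}(w')\le\rho^{|\mathcal Z|}.
$$

The last step uses $\|\mathbf K'\|=1$ and $\sum_wr_{\mathcal I}(w)^2=\sum_{w'}r_{\mathcal I'}(w')^2=m^{-|\mathcal Z|}$. Since $\mathbb E\rho^{|\mathcal Z|}=\theta^t$, (12) gives

$$
\mathbf f_1^\top\mathbf M\mathbf f_1\le\tau^6\theta^t=\theta^{t/4}.\tag{13}
$$

*Step 4: The part $\mathbf f_2$.* By Step 1,

$$
\mathbf f_2^\top\mathbf M\mathbf f_2\le\mathbb E_{\mathcal I}\,|\mathbf f_2|^\top\big(\mathbf U^{\otimes\mathcal I}\otimes\tilde{\mathbf K}^{\otimes([t]\setminus\mathcal I)}\big)|\mathbf f_2|\le\mathbb E_{\mathcal I}\big\|\mathbf U_{\mathcal I}|\mathbf f_2|\big\|^2.
$$

Write $|\mathbf f_2|=\mathbf p_{\mathcal I}+\mathbf q_{\mathcal I}$, where $\mathbf p_{\mathcal I}$ is the restriction to the vertices that are light for $\mathcal I$. Each vertex in the support of $\mathbf f_2$ is light with probability less than $\tau^{-2}$, so

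$$
\mathbb E\|\mathbf U_{\mathcal I}\mathbf p_{\mathcal I}\|^2\le\mathbb E\|\mathbf p_{\mathcal I}\|^2\le\tau^{-2}.
$$

At a vertex that is not light, $r_{\mathcal I}(v)>0$ and $|f(v)|\le f(v)^2/(\tau r_{\mathcal I}(v))$. Averaging over the coordinates in $\mathcal I$ gives $\mathbf 0\le\mathbf U_{\mathcal I}\mathbf q_{\mathcal I}\le\mathbf r_{\mathcal I}/\tau$, and hence $\|\mathbf U_{\mathcal I}\mathbf q_{\mathcal I}\|^2\le\tau^{-2}$. Together these bounds yield

$$
\mathbf f_2^\top\mathbf M\mathbf f_2\le4\tau^{-2}=4\theta^{t/4}.\tag{14}
$$

Finally, $\mathbf M\succeq0$ implies $\mathbf f^\top\mathbf M\mathbf f\le2\mathbf f_1^\top\mathbf M\mathbf f_1+2\mathbf f_2^\top\mathbf M\mathbf f_2$. By (13) and (14), this is at most $10\theta^{t/4}$. ∎

## Appendix B: Proofs of Propositions 1 and 2

By (6), any ratio below $t/(8C)$ distinguishes YES from NO. Formulas of bounded size can be solved directly, so we may assume that $m$ is large.

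For Proposition 1, use Proposition 4(b) with $t=\lfloor(\log\Delta)/C\rfloor$. For fixed $\Delta$, the reduction takes polynomial time. Each row has at most $\Delta$ nonzero entries, and the gap is $\Omega(\log\Delta)$.

For Proposition 2, use Proposition 4(a). Both $\log n$ and the logarithm of the total running time, including the assumed approximation algorithm, are $O(t\log(2m/t))$. The constant in the bound on $\log n$ does not depend on the algorithm. Each part follows from (F1) by a choice of $t$.

1. Take $t$ to be a sufficiently large constant. The total time is polynomial.

2. Take $t=\lceil(\log m)^{2/\epsilon}\rceil$. The total time is quasi-polynomial, and $(\log n)^{1-\epsilon}=O(t^{1-\epsilon}\log m)=o(t)$.

3. Take $t=\lceil m/\log^{\kappa+1}m\rceil$. Then $\log n=O(t\log\log m)$, and the total time is $2^{o(m/\log^\kappa m)}$. The function $u/\log\log u$ is eventually increasing and $\log\log t\sim\log\log m$, so $\log n/\log\log\log n=O(t)$. A sufficiently small $c$ puts the ratio below $t/(8C)$.

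4. Given the algorithm, take $t=\lceil\zeta m\rceil$ for a small constant $\zeta>0$. The total time is $2^{O(\zeta\log(2/\zeta)m)}$, which is below $2^{\eta m}$ once $\zeta$ is small enough. For this fixed $\zeta$ we have $\log n=O(t)$, and $n\ge t$ tends to infinity with $m$. A ratio $o(\log n)$ is therefore $o(t)$. ∎
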